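\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{Stable matrices, idempotents and uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The representation of a two-valued kernel by vectors and linear functionals has been
studied in several subjects. In harmonic analysis, the idempotent theorem of
Cohen [9] and Host [14] determines the subsets of a group whose characteristic
functions are coefficients of unitary representations. In learning theory, one asks
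which concept classes can be realized by half-spaces with a margin [1] [4].

For reflexive spaces the answer is classical. By Grothendieck's double limit
criterion [12] and the factorization theorem of Davis, Figiel, Johnson and
Pe{\l}czy\'nski [10], the only obstruction is an infinite ladder; Megrelishvili [18]
gave the equivariant version. For uniformly convex spaces this method is not available,
since Beauzamy [3] showed that the corresponding factorization theorem is false. In this
paper we determine the two-valued kernels which can be represented in a uniformly convex
space.

A sign matrix is a function $M:A\times B\to\{-1,1\}$, where $A$ and $B$ are nonempty
sets. A \emph{margin representation} of $M$ in a Banach space $X$ consists of bounded
families $(x_a)_{a\in A}$ in $X$ and $(y_b)_{b\in B}$ in $X^*$ such that
\[
M(a,b)\,\langle x_a,y_b\rangle\geq 1\qquad\text{for all }a\in A,\ b\in B.
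\]
It is \emph{exact} if $\langle x_a,y_b\rangle=M(a,b)$ for all $a$ and $b$. A ladder of
length $N$ consists of $a_1,\dots,a_N\in A$ and $b_1,\dots,b_N\in B$ such that
$M(a_r,b_l)=1$ if and only if $r\leq l$. The matrix is \emph{stable} if the lengths of
its ladders are bounded. By results of Shelah [24] and Hodges [13], this holds if and
only if $M$ has finite Littlestone dimension (the definition is recalled in Section 3;
see also [8]).

Our main result is the following.

\begin{theo}
For a sign matrix $M$, the following conditions are equivalent:
\begin{enumerate}
\item[(1)] $M$ is stable;
\item[(2)] $M$ has a margin representation in a uniformly convex Banach space;
\item[(3)] $M$ has an exact representation in a uniformly convex Banach space.
\end{enumerate}
If $M$ has Littlestone dimension at most $D$, then in {\rm (3)} the modulus of convexity
and the bounds on $\|x_a\|$ and $\|y_b\|$ can be chosen to depend only on $D$. One can
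also arrange that $x_a$ depends only on the row $M(a,\cdot)$, and that the automorphism
group of $M$ acts on $X$ by linear isometries with $gx_a=x_{ga}$ and
$y_{gb}=y_b\circ g^{-1}$.
\end{theo}

Here an automorphism is a pair of permutations of $A$ and $B$ preserving $M$. Banach
spaces are real. Recall that $X$ is uniformly convex if there is a function $\delta>0$
on $(0,2]$, called a modulus of convexity, such that $\|x\|\leq1$, $\|x'\|\leq 1$ and
$\|x-x'\|\geq t$ imply $\|\frac{x+x'}{2}\|\leq 1-\delta(t)$.

Runde [23] showed that the Cohen--Host theorem does not extend to isometric
representations on uniformly convex spaces, which leaves the problem of describing the
sets that do occur. Following Terry and Wolf [26], call a subset $E$ of a group $G$
stable if the matrix $M_E(a,b)=2\cdot 1_E(b^{-1}a)-1$ is stable. Theorem 1.1 gives a
complete answer.

\begin{cor}
Let $G$ be a topological group and let $E\subseteq G$. The function $1_E$ is a
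coefficient $g\mapsto\langle\pi(g)x,y\rangle$ of a strongly continuous isometric
representation of $G$ on a uniformly convex Banach space if and only if $E$ is stable
and $EU=E$ for some open subgroup $U$.
\end{cor}

For example, let $E$ be any set of integers whose nonzero differences are all distinct.
Then $1_E(n)=\langle T^nx,y\rangle$ for an invertible isometry $T$ of a uniformly convex
space.

If the columns of $M$ are regarded as concepts on $A$, then finite Littlestone dimension
means that they can be learned online with a bounded number of mistakes [17]. So
Theorem 1.1 says that every such class consists of half-spaces with a margin in a
uniformly convex space. Ashlagi, Livni, Moran and Waknine [1] asked to what extent
learnability can be explained by margin representations in Banach spaces. They gave
real-valued classes for which it cannot, using the rate of learning as the margin tends
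to zero. That argument does not apply to a two-valued class. For two-valued classes,
Theorem 1.1 gives a positive answer for online learning, and part (1) of the next result
gives a negative answer for statistical learning. Part (2) shows that the space in
Theorem 1.1 has to depend on $D$.

\begin{theo}
\begin{enumerate}
\item[(1)] There is a sign matrix of Vapnik--Chervonenkis dimension at most $3$ which has
no margin representation in any Banach space of nontrivial type.
\item[(2)] For every Banach space $X$ of nontrivial type, there is a stable sign matrix
with no margin representation in $X$.
\end{enumerate}
\end{theo}

A space has nontrivial type if it does not contain the spaces $\ell_1^n$ uniformly. Every
uniformly convex space has this property. Theorem 1.3 is a short deduction from
inequalities of Lafforgue [16] and Bourgain [6].

The substance of the paper is the implication (1) $\Rightarrow$ (3) in Theorem 1.1. We
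build a space of functions on $B$ out of atoms, each of which depends on finitely many
rows and is supported on finitely many sets of a given rank. The main new step is a
decomposition of a martingale sum of atoms into three parts: one is small, one is
supported on very few sets, and one is supported on sets of lower rank. Stability is
used to obtain the third part.

The closest earlier results concern operators. Beauzamy [3] studied uniformly
convexifying operators. Srebro, Sridharan and Tewari [25] showed that online learnability
produces a function on the convex hull of the concepts which is uniformly convex with
respect to a second, weaker norm. The difficulty in Theorem 1.1 is to obtain a single
norm. Our norm is modelled on approximation spaces [19], and the method of gaining type
from a count of pieces is related to the work of Pisier and Xu [22]. We also use
Littlestone's prediction rule [17] and the experts of Ben-David, P\'al and
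Shalev-Shwartz [5].

The classical uniformly convex spaces do not suffice. The incidence matrix of a
projective plane of order $p$ has Littlestone dimension at most $2$. The difference
between averaging over the points of a line and averaging over all points has norm at
most $p^{-1/2}$ on scalar $L^2$. Uniformly bounded margin representations of these
matrices in $X$ keep its norm on $X$-valued $L^2$ away from zero. So $X$ cannot be an
$L^r$-space with $1<r<\infty$, or more generally a uniformly curved space in the sense of
Pisier [21]. In this connection we mention the recent construction [27] of a
superreflexive space whose unit sphere does not embed uniformly into Hilbert space.

Section 2 contains the facts about martingales and renorming that we need. The Banach
space of a stable matrix is constructed in Section 3, and its martingale inequality is
established in Section 4. Theorem 1.3 is proved in Section 5. The proofs of Theorem 1.1
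and Corollary 1.2 are completed in Section 6.

\section{Martingales and uniform convexity}

This section reduces the construction of a uniformly convex norm to one inequality.

Let $\eps=(\eps_1,\dots,\eps_m)$ be uniformly distributed in $\{-1,1\}^m$. A sequence
$z_1,\dots,z_m$ of functions of $\eps$, with values in any set, is \emph{predictable} if
each $z_i$ depends only on $\eps_1,\dots,\eps_{i-1}$. Burkholder's inequality [7] states
that, for $q\geq2$ and real predictable $c_i$,
\begin{equation}\label{burk}
\E\Big|\sum_i\eps_ic_i\Big|^q\leq C_q\,\E\Big(\sum_ic_i^2\Big)^{q/2}.
\end{equation}

We shall use the following results of James [15], Enflo [11] and Pisier [20].

\begin{theo}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(1)] If $X$ is not superreflexive, there is $\theta>0$ such that for every $N$ there
are $x_1,\dots,x_N$ and $y_1,\dots,y_N$ in the unit balls of $X$ and $X^*$ with
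$\langle x_r,y_l\rangle=\theta$ for $r\leq l$ and $\langle x_r,y_l\rangle=0$ for $r>l$.
\item[(2)] If $X$ is superreflexive, it has an equivalent norm with modulus of convexity
$ct^r$ for some $c>0$ and $r<\infty$.
\item[(3)] If $X$ is uniformly convex, there are $p>1$ and $C$ such that
$\E\|\sum_i\eps_ix_i\|^p\leq C\sum_i\E\|x_i\|^p$ for all predictable sequences in $X$.
\end{enumerate}
\end{theo}

\begin{prop}
Fix $q\geq2$ and $C>0$. Let $X$ be a Banach space such that
\begin{equation}\label{mart}
\E\Big\|\sum_{i=1}^m\eps_ix_i\Big\|^q\leq C\,m^{3q/4-1}\sum_{i=1}^m\E\|x_i\|^q
\end{equation}
whenever $m$ is a power of $2$ and $x_1,\dots,x_m$ is predictable. Then $X$ has an
equivalent uniformly convex norm which is preserved by all surjective linear isometries
of $X$. The equivalence constant and the modulus depend only on $q$ and $C$.
\end{prop}

{\noindent {\it Proof:}} We first show that (\ref{mart}) implies superreflexivity.
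Otherwise take $x_r$ and $y_l$ as in part (1) of Theorem 2.1, with $N=2^m$. Put
\[
l=1+\sum_{i=1}^m\frac{1+\eps_i}{2}\,2^{m-i},\qquad
r_i=1+2^{m-i}+\sum_{h<i}\frac{1+\eps_h}{2}\,2^{m-h}.
\]
The sequence $r_i$ is predictable, and $r_i\leq l$ exactly when $\eps_i=1$. Evaluating on
$y_l$ gives $\E\|\sum_i\eps_ix_{r_i}\|\geq\theta m/2$. This contradicts (\ref{mart}) for
large $m$.

Next we claim that there is $k=k(q,C)$ such that every space satisfying (\ref{mart}) has
a norm $|\cdot|_0$ with $\|x\|\leq|x|_0\leq k\|x\|$ and with modulus of convexity
$\delta_0(t)=(t/k)^k$. If not, choose a counterexample $X_k$ for each $k\geq 3$. The
$\ell_q$-sum of the $X_k$ also satisfies (\ref{mart}). Apply part (2) of Theorem 2.1 to
this sum and restrict the resulting norm to $X_k$. For large $k$ we get a contradiction.

Finally, as in [2], put $|x|=\sup_T|Tx|_0$, where $T$ runs over the surjective linear
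isometries of $X$. This norm is invariant, and $\|x\|\leq|x|\leq k\|x\|$. If
$|x-x'|\geq t$, then $|Tx-Tx'|_0\geq t/k$ for every $T$. Hence $\delta_0(t/k)$ is a
modulus of convexity for $|\cdot|$.
\begin{flushright}$\Box$\end{flushright}

\section{The Banach space of a stable matrix}

In this section, we recall the rank function of a sign matrix $M$ and use it to define a
norm on a space of functions on $B$.

For $H\subseteq B$, $a\in A$ and $\sigma=\pm1$, let
\[
H(a,\sigma)=\{b\in H:\ M(a,b)=\sigma\}.
\]
The rank of $H$ is defined inductively. We have $\rk\emptyset=-1$, and $\rk H\geq0$ if
$H\neq\emptyset$. For $r\geq0$, we have $\rk H\geq r+1$ if there is $a\in A$ such that
both $H(a,1)$ and $H(a,-1)$ have rank at least $r$. The number $\rk B$ is the
\emph{Littlestone dimension} of $M$.

From now until the end of Section 4, we assume that $\rk B\leq D$, where $D\geq1$ is an
integer. If $H\neq\emptyset$, the sets $H(a,1)$ and $H(a,-1)$ cannot both have the same
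rank as $H$. We can therefore fix a function $g_H:A\to\{-1,1\}$ such that
\begin{equation}\label{drop}
\rk H(a,-g_H(a))<\rk H\qquad\text{for all }a\in A.
\end{equation}
This is Littlestone's prediction rule [17]. It is used in the estimates, but not in the
definition of the norm.

\begin{defi}
Let $0\leq j\leq D$ and $I\subseteq A$. A cell of level $j$ over $I$ is a nonempty set of
rank at most $D-j$ which is the intersection of at most $j$ sets $B(a,\sigma)$ with
$a\in I$.
\end{defi}

The set $B$ is a cell of level $0$. Let $H$ be a cell of level $j$ over $I$ and let
$a\in I$. By (\ref{drop}), the set $H(a,-g_H(a))$ is either empty or a cell of level
$j+1$ over $I$. It is empty if $j=D$.

We say that a function $w$ on $B$ is \emph{determined by $I$} if $w(b)$ depends only on
the signs $M(a,b)$, $a\in I$.

\begin{defi}
Let $0\leq j\leq D$ and $n\geq1$. A $(j,n)$-atom is a function $w:B\to[-1,1]$ for which
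there are a set $I\subseteq A$ and a family of at most $n$ cells of level $j$ over $I$
such that
\begin{enumerate}
\item[(1)] $I$ has at most $Dn$ elements;
\item[(2)] $w$ is determined by $I$;
\item[(3)] $w$ vanishes outside the union of the cells.
\end{enumerate}
\end{defi}

The zero function is an atom, the negative of an atom is an atom, and a $(j,n)$-atom is a
$(j,n')$-atom for all $n'\geq n$. Every row $M(a,\cdot)$ is a $(0,1)$-atom.

We fix the constants
\[
s_j=2^{-2j-3},\qquad K=2^{2D+4},\qquad q=8D(K+1).
\]
Note that $s_j\leq1/8$, $s_{j+1}=s_j/4$ and $Ks_j\geq2$ for $0\leq j\leq D$. The letter
$C$ will denote constants depending only on $D$.

\begin{defi}
A molecule is a finite sum
\[
\sum_{j=0}^D\sum_{k\geq0}\lambda_{j,k}\,2^{-s_jk}\,w_{j,k},
\]
where $w_{j,k}$ is a $(j,2^k)$-atom, $\lambda_{j,k}\geq0$ and
$\sum_{j,k}\lambda_{j,k}^q\leq1$. We let $X_0$ be the linear span of the molecules, and
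we let $\|\cdot\|$ be the Minkowski functional of their convex hull.
\end{defi}

Every molecule is bounded by $\sum_{j,k}2^{-s_jk}<\infty$. Hence
\begin{equation}\label{sup}
\|f\|_\infty\leq C\|f\|\qquad\text{for all }f\in X_0.
\end{equation}
In particular, $\|\cdot\|$ is a norm. We define $X(M)$ to be the completion of $X_0$. By
homogeneity,
\begin{equation}\label{mol}
\Big\|\sum_{j,k}\lambda_{j,k}\,2^{-s_jk}\,w_{j,k}\Big\|^q\leq\sum_{j,k}\lambda_{j,k}^q
\end{equation}
for every finite sum with $\lambda_{j,k}\geq0$ and one $(j,2^k)$-atom $w_{j,k}$ for each
pair $(j,k)$.

\section{Martingale sums of atoms}

In this section, we prove that $X(M)$ satisfies (\ref{mart}). We begin with atoms of a
fixed level and a fixed size.

\begin{lem}
Let $0\leq j\leq D$, and let $m$ and $n$ be powers of $2$. Let $w_1,\dots,w_m$ be
predictable $(j,n)$-atoms, and let $\lambda_1,\dots,\lambda_m\geq0$ be predictable. Put
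\[
S=\sum_{i=1}^m\eps_i\lambda_iw_i,\qquad\Lambda=\Big(\sum_{i=1}^m\lambda_i^2\Big)^{1/2}.
\]
For each $\eps$ there is a decomposition
\[
S=\tau\,w'+\sqrt m\,\Lambda\,w''+2\sqrt m\,\Lambda\,w'''
\]
with the following properties:
\begin{enumerate}
\item[(1)] $w'$ is a $(j,mn)$-atom, $\tau\geq0$, and
$\E\,\tau^q\leq C\,m^{q/8}\,\E\,\Lambda^q$;
\item[(2)] if $n<m^K$, then $w''=w'''=0$;
\item[(3)] if $n\geq m^K$, then $w''$ is a $(j,n/m^K)$-atom, and $w'''$ is a
$(j+1,Dm^2n^2)$-atom, or is zero when $j=D$.
\end{enumerate}
\end{lem}

{\noindent {\it Proof:}} Choose predictably, for each $w_i$, a set $I_i$ and cells
$H_{i,1},H_{i,2},\dots$ as in Definition 3.2. Let $I=\bigcup_iI_i$. Then $|I|\leq Dmn$,
the function $S$ is determined by $I$, and $S$ vanishes outside the union of the cells
$H_{i,t}$, of which there are at most $mn$. We also have
\[
\|S\|_\infty\leq\sum_i\lambda_i\leq\sqrt m\,\Lambda .
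\]

\medskip
{\noindent {\it Case 1: $n<m^K$.}} We take $\tau=\|S\|_\infty$, so that $S$ is $\tau$
times a $(j,mn)$-atom. We estimate $\tau$ with the experts of [5].

Let $N=Dmn$. Form a list $a_1,\dots,a_N$ consisting of $m$ blocks of length $Dn$. The
$i$-th block enumerates $I_i$ and is padded with a fixed element of $A$. For
$J\subseteq\{1,\dots,N\}$, define sets $G^J_r$ by $G^J_0=B$ and
\[
G^J_r=\begin{cases}G(a_r,\,g_G(a_r))&\text{if }r\notin J,\\
G(a_r,\,-g_G(a_r))&\text{if }r\in J,\end{cases}\qquad\text{where }G=G^J_{r-1}.
\]
If $G=\emptyset$, we put $G_r^J=\emptyset$. Given $b\in B$, we can decide successively
whether $r\in J$ in such a way that $b\in G^J_r$ for all $r$. By (\ref{drop}), the rank
decreases at each $r\in J$, so $|J|\leq D$.

The set $G^J_{iDn}$ depends only on $\eps_1,\dots,\eps_{i-1}$, and $w_i$ is constant on
it. Let $c_{J,i}$ be this constant, or $0$ if the set is empty. Every value of $S$ is of
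the form $\sum_i\eps_i\lambda_ic_{J,i}$ with $|J|\leq D$. There are at most $(N+1)^D$ such
sets $J$, and $N\leq Dm^{K+1}$. By (\ref{burk}),
\[
\E\,\tau^q\leq(N+1)^D\,C_q\,\E\,\Lambda^q\leq C\,m^{D(K+1)}\,\E\,\Lambda^q
=C\,m^{q/8}\,\E\,\Lambda^q.
\]

\medskip
{\noindent {\it Case 2: $n\geq m^K$.}} Let $L$ be the union of the sets $H(a,-g_H(a))$,
where $H$ runs over the cells $H_{i,t}$ and $a$ runs over $I$. Then $L$ is a union of at
most $Dm^2n^2$ cells of level $j+1$ over $I$, and $L=\emptyset$ if $j=D$. For
$H=H_{i,t}$, we have
\begin{equation}\label{generic}
M(a,b)=g_H(a)\qquad\text{for all }a\in I\text{ and }b\in H\setminus L.
\end{equation}
In particular, $S$ is constant on each set $H_{i,t}\setminus L$.

For a function $g:A\to\{-1,1\}$, let $w_l[g]$ be the constant value of $w_l$ on the set
\[
\{b\in B:\ M(a,b)=g(a)\text{ for all }a\in I_l\},
\]
or $0$ if this set is empty. For $1\leq i\leq m$ and $1\leq t\leq n$, define
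\[
S_{i,t}=\sum_{l=i}^m\eps_l\,\lambda_l\,w_l[g_{H_{i,t}}].
\]
We put $S_{i,t}=0$ if $w_i$ has fewer than $t$ cells. The cell $H_{i,t}$ depends only on
$\eps_1,\dots,\eps_{i-1}$, and the sum starts at $l=i$. Its coefficients are therefore
predictable, and (\ref{burk}) gives $\E|S_{i,t}|^q\leq C_q\,\E\,\Lambda^q$. Define $\tau$
by
\[
\tau^q=\frac{m^K}{n}\sum_{i,t}|S_{i,t}|^q.
\]
Then $\E\,\tau^q\leq C_q\,m^{K+1}\,\E\,\Lambda^q\leq C\,m^{q/8}\,\E\,\Lambda^q$. Moreover,
for every $\eps$, at most $n/m^K$ pairs $(i,t)$ satisfy $|S_{i,t}|>\tau$.

Now fix $\eps$ and order the pairs $(i,t)$ lexicographically. Suppose that $b\notin L$
lies in some cell, and let $(i,t)$ be the first pair with $b\in H_{i,t}$. We call it the
first pair of $b$. For $l<i$, the point $b$ lies in no cell of $w_l$, so $w_l(b)=0$.
Together with (\ref{generic}), this gives
\begin{equation}\label{value}
S(b)=S_{i,t}.
\end{equation}

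Call $(i,t)$ \emph{exceptional} if it is the first pair of some $b\notin L$ and
$|S_{i,t}|>\tau$. For such a pair, $S=S_{i,t}$ on all of $H_{i,t}\setminus L$, because $S$
is constant on this set. Define a function $u$ on $B$ by $u(b)=S_{i,t}$, where $(i,t)$ is
the first exceptional pair with $b\in H_{i,t}$. If there is no such pair, put $u(b)=0$.

The function $u$ is supported on at most $n/m^K$ cells of level $j$. It is determined by
the rows defining these cells, and there are at most $Dn/m^K$ of them. Since
$\|u\|_\infty\leq\sqrt m\,\Lambda$, we can write $u=\sqrt m\,\Lambda\,w''$, where $w''$ is
a $(j,n/m^K)$-atom.

Let $b\notin L$. If $b$ lies in the cell of an exceptional pair, then $u(b)=S(b)$.
Otherwise $u(b)=0$, and $|S(b)|\leq\tau$ by (\ref{value}), or $S(b)=0$ if $b$ lies in no
cell. Thus $|S-u|\leq\tau$ outside $L$. The functions $S$, $u$ and $1_L$ are all
determined by $I$. Hence $(S-u)1_{B\setminus L}=\tau w'$, where $w'$ is a $(j,mn)$-atom.

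It remains to consider $(S-u)1_L$. This function is determined by $I$, is supported on
$L$, and is bounded by $2\sqrt m\,\Lambda$. It is therefore of the form
$2\sqrt m\,\Lambda\,w'''$ with $w'''$ as in (3).
\begin{flushright}$\Box$\end{flushright}

\begin{prop}
The space $X(M)$ satisfies {\rm (\ref{mart})} with $q=8D(K+1)$ and a constant depending
only on $D$.
\end{prop}

{\noindent {\it Proof:}} Let $m=2^\mu$. By density, we may assume that the predictable
sequence $x_i$ takes its values in $X_0$. Put $\rho_i=2\|x_i\|$. For each $i$ and each
value of $(\eps_1,\dots,\eps_{i-1})$, write $x_i$ as $\rho_i$ times a finite convex
combination of molecules. Select one molecule from each of these combinations, at random
and with the given weights. Then $\sum_i\eps_ix_i$ is an average of sums
$\sum_i\eps_iz_i$, where
\[
z_i=\sum_{j,k}\lambda_{i,j,k}\,2^{-s_jk}\,w_{i,j,k},\qquad
\sum_{j,k}\lambda_{i,j,k}^q\leq\rho_i^q,
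\]
and the coefficients and atoms are predictable. By convexity, it is enough to bound
$\E\|\sum_i\eps_iz_i\|^q$.

For each $(j,k)$, apply Lemma 4.1 with $n=2^k$ to
$S_{j,k}=\sum_i\eps_i\lambda_{i,j,k}w_{i,j,k}$. Denote the resulting numbers by
$\tau_{j,k}$ and $\Lambda_{j,k}$. We obtain
\[
\sum_i\eps_iz_i=\sum_{j,k}2^{-s_jk}S_{j,k}=Z'+Z''+Z''',
\]
where $Z'$, $Z''$ and $Z'''$ collect the terms containing $w'$, $w''$ and $w'''$. Only
the indices $k\geq K\mu$ contribute to $Z''$ and $Z'''$. Let $d=\lceil\log_2D\rceil$. We
rewrite each of the three sums in the form used in (\ref{mol}).
\begin{enumerate}
\item[(1)] In $Z'$, the term coming from $(j,k)$ has index $(j,k+\mu)$ and coefficient
\[
m^{s_j}\,\tau_{j,k}\leq m^{1/8}\,\tau_{j,k}.
\]
\item[(2)] In $Z''$, it has index $(j,k-K\mu)$ and coefficient
\[
m^{1/2-Ks_j}\,\Lambda_{j,k}\leq\Lambda_{j,k}.
\]
\item[(3)] In $Z'''$, it has index $(j+1,\,2k+2\mu+d)$ and coefficient
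\[
2\sqrt m\;2^{-s_jk+s_j(2k+2\mu+d)/4}\,\Lambda_{j,k}
\leq C\,m^{(1+s_j-Ks_j)/2}\,\Lambda_{j,k}\leq C\,\Lambda_{j,k}.
\]
\end{enumerate}
In each case, different pairs $(j,k)$ give different indices. Hence (\ref{mol}) and part
(1) of Lemma 4.1 imply
\[
\E\Big\|\sum_i\eps_iz_i\Big\|^q
\leq C\sum_{j,k}\big(m^{q/8}\,\E\,\tau_{j,k}^q+\E\,\Lambda_{j,k}^q\big)
\leq C\,m^{q/4}\sum_{j,k}\E\,\Lambda_{j,k}^q.
\]
By H\"older's inequality, $\Lambda_{j,k}^q\leq m^{q/2-1}\sum_i\lambda_{i,j,k}^q$. The right
side is therefore at most $C\,m^{3q/4-1}\sum_i\E\,\rho_i^q$.
\begin{flushright}$\Box$\end{flushright}

\section{Matrices without a margin}

In this section, we prove Theorem 1.3. After rescaling, a margin representation consists
of families in the unit balls of $X$ and $X^*$ with
$M(a,b)\langle x_a,y_b\rangle\geq\gamma$ for some $\gamma>0$. We use this normalization.
The symbol $\E$ now denotes an average over a finite set.

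Part (1) of the following theorem is due to Lafforgue [16]. Part (2) follows from
Bourgain's Hausdorff--Young inequality [6]; it is also used in this form in [16].

\begin{theo}
Let $X$ be a Banach space of nontrivial type. There are $C_X$ and $\alpha>0$ with the
following properties.
\begin{enumerate}
\item[(1)] Let $R_n=\F_2[t]/(t^n)$. For every $f:R_n^2\to X$,
\[
\E_{c,e}\Big\|\E_u\big(f(u,cu+e)-f(u,cu+e+t^{n-1})\big)\Big\|^2
\leq C_X\,2^{-\alpha n}\,\E_{u,v}\|f(u,v)\|^2,
\]
where $c,e,u,v$ range over $R_n$.
\item[(2)] Let $\beta$ be a nondegenerate bilinear form on $\F_2^N$. For all families
$(x_a)$ and $(y_b)$ in the unit balls of $X$ and $X^*$, indexed by $\F_2^N$,
\[
\big|\E_{a,b}\,(-1)^{\beta(a,b)}\langle x_a,y_b\rangle\big|\leq C_X\,2^{-\alpha N}.
\]
\end{enumerate}
\end{theo}

{\noindent {\it Proof of Theorem 1.3:}} For part (1), take $A=\F_2[t]^2$ and
$B=\F_2[t]^2\times\mathbb{N}$. Put $M((u,v),(c,e,n))=1$ if and only if $t^n$ divides
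$v-cu-e$.

Recall that the Vapnik--Chervonenkis dimension is the largest size of a set of rows on
which the columns realize all sign patterns. Consider four rows $(u_i,v_i)$. The vectors
$(1,u_i,v_i)$ satisfy a linear relation with coefficients $p_i\in\F_2[t]$, not all
divisible by $t$. Say that $t$ does not divide $p_4$. For every column we have
$\sum_ip_i(v_i-cu_i-e)=0$. So if $t^n$ divides $v_i-cu_i-e$ for $i=1,2,3$, it also does
for $i=4$. The pattern $(1,1,1,-1)$ does not occur, and the dimension is at most $3$.

Suppose that $M$ has a margin representation in a space $X$ of nontrivial type. Identify
$R_n$ with the polynomials of degree less than $n$, and let $f(u,v)=x_{(u,v)}$. The
functional $y_{(c,e,n)}$ is at least $\gamma$ on $f(u,cu+e)$ and at most $-\gamma$ on
$f(u,cu+e+t^{n-1})$. Part (1) of Theorem 5.1 gives $4\gamma^2\leq C_X2^{-\alpha n}$ for
all $n$, which is impossible.

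For part (2), let $\alpha$ be the exponent of $X$ in Theorem 5.1, and choose an integer
$D>1/\alpha$. Take $A=B=\overline{\F}_2^{\,D}$, and put $M(a,b)=1$ if and only if
$a\cdot b=0$. If $H(a,-1)$ is nonempty, then $H(a,1)$ spans a proper subspace of the span
of $H$. By induction, $\rk H$ is at most the dimension of the span of $H$. So $M$ is
stable.

Suppose that $M$ has a margin representation in $X$. Let $F=\F_{2^n}$ and
$\chi(z)=(-1)^{\operatorname{Tr}z}$. For $z\in F$, averaging over $a,b\in F^D$, define
\[
\Phi_z=2^n\,\E_{a,b}\,1_{\{a\cdot b=z\}}\langle x_a,y_b\rangle
=\sum_{\xi\in F}\chi(\xi z)\,\E_{a,b}\,\chi(\xi\,a\cdot b)\langle x_a,y_b\rangle.
\]
The probability that $a\cdot b=0$ is at least $2^{-n}$. Hence $\Phi_0\geq\gamma$, while
$\Phi_1\leq0$. The term $\xi=0$ cancels in $\Phi_0-\Phi_1$. For $\xi\neq0$, the form
$\operatorname{Tr}(\xi\,a\cdot b)$ is nondegenerate on $F^D\cong\F_2^{nD}$. By part (2) of
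Theorem 5.1,
\[
\gamma\leq\Phi_0-\Phi_1\leq2C_X\,2^{\,n(1-\alpha D)}.
\]
This fails for large $n$.
\begin{flushright}$\Box$\end{flushright}

\section{The proof of the main result}

We now combine the results of Sections 2, 3 and 4.

\medskip
{\noindent {\it Proof of Theorem 1.1:}} Assume that $M$ is stable, and choose $D\geq1$
with $\rk B\leq D$. Let $X=X(M)$ and $x_a=M(a,\cdot)$. Since $x_a$ is a $(0,1)$-atom, we
have $\|x_a\|\leq1$. By (\ref{sup}), evaluation at $b$ extends to a functional $y_b$ on
$X$ with $\|y_b\|\leq C$. Clearly $\langle x_a,y_b\rangle=M(a,b)$.

An automorphism $g$ of $M$ acts on functions by $(gf)(b)=f(g^{-1}b)$. It preserves ranks,
and therefore cells, atoms and molecules. So it defines a surjective linear isometry of
$X$, and $gx_a=x_{ga}$, $y_{gb}=y_b\circ g^{-1}$.

By Propositions 4.2 and 2.2, the space $X$ has an equivalent uniformly convex norm which
is invariant under this action. The equivalence constant and the modulus depend only on
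$D$. This proves (3), together with the additional assertions.

It is obvious that (3) implies (2). Assume (2), and suppose that $\rk B\geq m$. By the
definition of rank, there are a predictable sequence $a_1,\dots,a_m$ in $A$ and points
$b(\eps)\in B$ such that $M(a_i,b(\eps))=\eps_i$ for all $i$ and $\eps$. Then
\[
\Big\langle\sum_{i=1}^m\eps_ix_{a_i},\,y_{b(\eps)}\Big\rangle\geq m .
\]
Part (3) of Theorem 2.1 gives $m^p\leq C'm$, where $p>1$ and $C'$ does not depend on $m$.
Hence $\rk B$ is finite, and $M$ is stable.
\begin{flushright}$\Box$\end{flushright}

{\noindent {\it Proof of Corollary 1.2:}} Suppose that $1_E(g)=\langle\pi(g)x,y\rangle$
for a strongly continuous isometric representation $\pi$ on a uniformly convex space $X$.
The vectors $(2\pi(a)x,1)$ and the functionals $(y\circ\pi(b^{-1}),-1)$ give an exact
representation of $M_E$ in the uniformly convex space $X\oplus_2\R$. So $E$ is stable by
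Theorem 1.1. If $\|\pi(u)x-x\|\,\|y\|<1$, then $1_E(gu)=1_E(g)$ for all $g$. Hence the
subgroup $U=\{u:\ Eu=E\}$ is open.

Conversely, suppose that $E$ is stable and that $EU=E$ for an open subgroup $U$. The
group $G$ acts on $M_E$ by left translation in both variables. Theorem 1.1 provides an
isometric representation $\pi$ of $G$ on a uniformly convex space $X$ with
\[
\langle\pi(g)x_1,y_1\rangle=M_E(g,1)=2\cdot1_E(g)-1 ,
\]
where the index $1$ is the identity of $G$. For $u\in U$, the rows $M_E(u,\cdot)$ and
$M_E(1,\cdot)$ coincide, so $\pi(u)x_1=x_1$. Let $G$ act trivially on the second summand
of $X\oplus_2\R$, and put $x=\frac12(x_1,1)$ and $y=(y_1,1)$. The corresponding
coefficient is $1_E$. Every vector in the orbit of $x$ has an open stabilizer. The
representation is therefore strongly continuous on the closed linear span of this orbit,
and we restrict it to that subspace.
\begin{flushright}$\Box$\end{flushright}

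\end{document}
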